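\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assume}[thm]{Assumption}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\T{\mathcal T}
\def\G{\mathcal G}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\ep{\varepsilon}

\begin{document}

\title[Neumann Homogenization with Random Pinning]{Homogenization of a Neumann Condition with Random Pinning via Integro-Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization for a dynamic Neumann problem whose boundary data oscillate randomly in space, in time, and in the unknown itself. The induced equation on the boundary is the standard model of a contact line or crack front driven through a disordered medium. The medium is bounded, Lipschitz, stationary, and of finite range in the tangential variables. We assume no sign or smallness condition, no isotropy and no minimal speed, so the result holds in every dimension and across the depinning transition. The limit is governed by a deterministic monotone force--velocity relation. In particular, a flat front has a deterministic asymptotic velocity for all but countably many driving forces.
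\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of The Main Result}
Let $d\geq1$, and let $\Sigma^1=\R^d\times(0,1)$ be the strip with bottom $\Sigma_0$, top $\Sigma_1$, and inner normal $n$ along $\Sigma_0$. We consider the limit $\ep\to0$ in
\begin{equation}\label{eq:bulk}
\begin{cases}
\Delta U^\ep=0&\text{in }\Sigma^1,\\
U^\ep=0&\text{on }\Sigma_1,\\
\partial_tU^\ep=\partial_nU^\ep+b(x,t)+g\big(\frac x\ep,\frac{U^\ep}\ep,\frac t\ep,\omega\big)&\text{on }\Sigma_0,
\end{cases}
\end{equation}
with $U^\ep=u_0$ on $\Sigma_0$ at $t=0$. The initial value $u_0$ and the load $b$ are bounded and Lipschitz throughout the paper. The medium $g=g(y,z,s,\omega)$ is a random field bounded by a constant $M$; the main case is the one in which it does not depend on $s$. The graph of $U^\ep$ can be thought of as a liquid surface that meets a dirty wall along $\Sigma_0$.

Because $g$ depends on $U^\ep/\ep$, the contact line can be pinned, and the limit is not a Neumann problem with averaged data. It is
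\begin{equation}\label{eq:bulkeff}
\begin{cases}
\Delta \bar U=0&\text{in }\Sigma^1,\\
\bar U=0&\text{on }\Sigma_1,\\
\partial_t\bar U\in\bar H(\partial_n\bar U+b,\nabla_x\bar U)&\text{on }\Sigma_0.
\end{cases}
\end{equation}
Here $\bar H$ is a \emph{velocity law}. By this we mean that $\bar H(F,p)=[H_*(F,p),H^*(F,p)]$ is a nonempty subinterval of $[F-M,F+M]$, that $H_*$ is lower and $H^*$ is upper semicontinuous on $\R\times\R^d$, and that
\begin{equation}\label{eq:mono}
H^*(F,p)\le H_*(F',p)\quad\text{whenever }F<F'.
\end{equation}
For each slope $p$, such a law is single valued outside a countable set of forces $F$, and it is continuous wherever it is single valued. Our main result is:

\begin{thm}\label{thm:main}
Let $g$ be bounded, Lipschitz, stationary, and of finite range of dependence in $y$, as detailed in Assumption \ref{as:g}. There is a deterministic velocity law $\bar H$ such that, almost surely, for all $u_0$ and $b$, the bounded solutions $U^\ep$ of \eqref{eq:bulk} converge locally uniformly in $\overline{\Sigma^1}\times[0,\infty)$ to the unique viscosity solution of \eqref{eq:bulkeff} with initial value $u_0$.
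\end{thm}

\begin{rem}
One example is $g=-\max_i\chi((y,z)-X_i)$, where $\{X_i\}$ is a Poisson process of any intensity and $\chi\geq0$ is a Lipschitz bump. Another is the Peierls--Nabarro force $g=\sin(2\pi z)+\sigma(y,\omega)$ with a random stress $\sigma$. If $|\sigma|\le\frac12$, constant barriers show that $\bar H(F,0)=\{0\}$ for $|F|<\frac12$, so pinning survives in the limit.
\end{rem}

Following Guillen and Schwab \cite{GS1,GS2}, we work entirely on $\Sigma_0=\R^d$. If $\J$ is the Dirichlet-to-Neumann map of the strip, then $u^\ep=U^\ep|_{\Sigma_0}$ solves
\begin{equation}\label{eq:ep}
u^\ep_t=\J u^\ep+b+g\big(\tfrac x\ep,\tfrac{u^\ep}\ep,\tfrac t\ep,\omega\big),\qquad u^\ep(\cdot,0)=u_0,
\end{equation}
and \eqref{eq:bulkeff} means
\begin{equation}\label{eq:eff}
u_t\in\bar H(\J u+b,\nabla u),\qquad u(\cdot,0)=u_0.
\end{equation}
We allow any operator $\J$ as in Assumption \ref{as:J}. It has a principal part $\I$ of order one and a mass $\kappa=-\J1\geq0$. For the strip $\I=-(-\Delta)^{1/2}$ and $\kappa=1$. For the half space $\J=\I$ and $\kappa=0$.

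\begin{thm}\label{thm:bdry}
Under Assumptions \ref{as:g} and \ref{as:J} there is a deterministic velocity law $\bar H$, depending only on $\I$ and the law of $g$, such that the following holds almost surely, for all $u_0$ and $b$.
\begin{enumerate}
\item[(i)] The family $u^\ep$ is precompact for locally uniform convergence, and every limit as $\ep\to0$ solves \eqref{eq:eff}.
\item[(ii)] If $\kappa>0$, then \eqref{eq:eff} has exactly one solution, so the whole family converges.
\item[(iii)] If $\kappa=0$, the conclusion of (ii) holds for the load $b+c$, for every $c\in\R$ outside a deterministic countable set that depends on $u_0$ and $b$.
\end{enumerate}
\end{thm}

The law $\bar H$ is the speed of a flat front in the microscopic problem
\begin{equation}\label{eq:cell}
w_s=\I w+F+g(y,w,s,\omega),\qquad w(y,0)=p\cdot y .
\end{equation}

\begin{thm}\label{thm:vel}
Under the same assumptions, let $w$ solve \eqref{eq:cell}. For every $(F,p)$ and $\eta>0$, and all large $T$,
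\[
\P\big(\operatorname{dist}(w(0,T)/T,\bar H(F,p))>\eta\big)\le2e^{-(\log T)^2}.
\]
For each $p$ and all but countably many $F$, the ratio $w(0,T)/T$ converges almost surely to the number $\bar H(F,p)$.
\end{thm}

We do not prove that the exceptional sets of forces are empty. They play no role in Theorem \ref{thm:main}.

\subsection{Heuristics}
When $g$ does not depend on $z$, constants can be added to solutions and correctors can be added to test functions. Both operations fail here, since a change of height of order one changes the forcing by order one. A small perturbation may grow like $e^{Ms}$, and near depinning there is no a priori lower bound on the speed. The tool that remains is the long range of $\I$: a part of the front that lags behind pulls back every other part. The proof has four steps.
\begin{itemize}
\item At the price of a small change in $F$, the solution up to time $\tau$ depends only on the medium within a distance of order $\tau\log\tau$.
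\item Suppose that at time $\tau$ the front lags by $\delta\tau$ behind a moving plane, with probability $\frac12$. Then most points see lagging regions of positive density within distance of order $\tau\log\tau$. These exert a force of order $1/\log\tau$.
\item One such force is negligible. But the sum over $\tau=4^k$, $N<k\le2N$, is of order $\sum1/k\approx\log2$, whatever $N$ is. This gives a fixed gain, and finitely many gains show that the front stays behind the plane with overwhelming probability.
\item The rare places where there is no gain are covered by peaks in the barrier, which produce the missing force themselves.
\end{itemize}
At each scale the median of the front is either behind or ahead of a given plane. So the argument, or its mirror image, always applies.

\subsection{Comments on the method}
The use of slowdowns of positive probability to force a typical slowdown is inspired by the work of Blondel, Hil\'ario and Teixeira \cite{BHT} on random walks in dynamic environments. Finite size criteria for interfaces appear in Bodineau--Teixeira \cite{BT} and Fischer--Ingmanns \cite{FI2}. The logarithm in the first step is related to the acceleration of ignition fronts under fractional diffusion \cite{ZZ}. We use no results from these papers. What we believe is new is the balance between this logarithm and the harmonic series.

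\section{Background and Assumptions}

\subsection{Background}\mbox{}

\textbf{Data independent of the unknown.} Periodic oscillatory Neumann problems in non-divergence form were treated in \cite{BDLS,CK,GS1,GS2}, among others. The strip geometry and the reduction to a nonlocal equation on $\Sigma_0$ are taken from \cite{GS1,GS2}. Feldman, Kim and Souganidis \cite{FKS} treated random Neumann data. There is no pinning in these problems.

\textbf{The periodic case with $u/\ep$.} Imbert and Monneau \cite{IM} homogenized first order equations that are periodic in $u/\ep$. The closest result to ours is that of Monneau and Patrizi \cite{MP}, who homogenized \eqref{eq:ep} with $\J=\I$ and periodic $g=-W'(z)+\sigma(y,s)$. Their effective law is continuous, and their proof rests on bounded correctors, which are not available in a random medium. Feldman and Huang \cite{FH} homogenized the Laplace and heat equations with a periodic Neumann condition of the form $\partial_nU=f(U/\ep)$.

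\textbf{The random case.} Equation \eqref{eq:cell} comes from the theory of contact lines \cite{JdG} and crack fronts \cite{GR}. Dondl, Scheutzow and Throm \cite{DST} proved that Poisson obstacles pin it at small forces; see also Dondl--Jesenko \cite{DJ}, which includes a homogenization result in the pinned regime. For local elasticity, criteria for pinning or positive speed are in \cite{BT,DDS}. Stochastic homogenization of forced geometric motions is known under a coercivity condition \cite{AC}, or under an effective minimum speed \cite{FI1,FI2}. To our knowledge, neither a velocity for \eqref{eq:cell} nor a homogenized equation valid at all forces had been obtained in a random medium.

\subsection{Assumptions}

\begin{assume}\label{as:g}
For some $M\geq1$ and every $\omega$, the function $g(\cdot,\omega):\R^d\times\R\times\R\to[-M,M]$ is $M$-Lipschitz. The law of $g$ is invariant under translations by $\Z^{d+2}$. If $\G(D)$ is the $\sigma$-algebra generated by $\{g(y,z,s):y\in D,\ z,s\in\R\}$, then $\G(D)$ and $\G(D')$ are independent whenever $\operatorname{dist}(D,D')>1$.
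\end{assume}

No decorrelation in $z$ or $s$ is required.

\begin{assume}\label{as:J}
$\J u=\I u+\rho*u$, where
\[
\I u(x)=\frac12\int_{\R^d}\big(u(x+h)+u(x-h)-2u(x)\big)K(h)\,dh .
\]
The kernel $K$ is even and homogeneous of degree $-d-1$, and $\Lambda^{-1}\le|h|^{d+1}K(h)\le\Lambda$. The function $\rho\in L^1\cap L^\infty$ is even, $K+\rho\geq0$, and $\kappa=-\int\rho\geq0$.
\end{assume}

We check this for the strip in Appendix \ref{sec:DtN}. Write $\I_R$ and $\I^R$ for the parts of $\I$ with $|h|<R$ and $|h|>R$. The following is the usual notion of solution for nonlocal equations; compare \cite{BI}.

\begin{DEF}
Let $u$ be bounded and uniformly continuous on $\R^d\times[0,T]$ for each $T$. It is a subsolution of the equation in \eqref{eq:eff} if, whenever $\varphi\in C^2$, $0<r<t$, and $u-\varphi$ attains its maximum over $\overline B_r(x)\times[t-r,t]$ at $(x,t)$,
\[
\varphi_t\le H^*(\I_r\varphi+\I^ru+\rho*u+b,\nabla\varphi)\quad\text{at }(x,t).
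\]
Supersolutions are defined with minima, the reverse inequality, and $H_*$. A solution is both, and takes the value $u_0$ at $t=0$.
\end{DEF}

\subsection{Notation}
\begin{itemize}
\item $(x,t)$ are macroscopic variables and $(y,s)$ are microscopic ones. We omit $\omega$.
\item $\T_Ru(y)=\frac12\int_{|h|>R}(u(y+h)+u(y-h))K(h)\,dh$. Thus $\I^Ru=\T_Ru-c_Ku/R$ for a constant $c_K>0$.
\item Lattice points are $\xi=(y_\xi,z_\xi,s_\xi)\in\Z^{d+2}$, and $\ell_\xi(y)=z_\xi+p\cdot(y-y_\xi)$.
\item $\Xi_T=\{\xi\in\Z^{d+2}:|\xi|\le T^4\}$, so $|\Xi_T|\le T^{5(d+2)}$ for large $T$.
\item In each argument the forces, slopes and speeds lie in a fixed bounded set. The constants $C,c>0$, and the meaning of ``large'', depend on this set and on $d,\Lambda,M$.
\end{itemize}

\section{Main Ideas of The Proof}

Let $w_\xi^{F,p}$ solve the equation in \eqref{eq:cell} for $s>s_\xi$, with value $\ell_\xi$ at $s=s_\xi$. Let $W_\xi^{F,p,R}$ solve the same problem with $g$ multiplied by $\min\{1,(R+1-|y-y_\xi|)_+\}$. It solves the true equation for $y\in B_R(y_\xi)$, and it is $\G(B_{R+1}(y_\xi))$-measurable. We drop $p$ from the notation when it is fixed. Set
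\[
\pi(T;F,p,v)=\P\big(w_0^{F,p}(0,T)>vT\big).
\]
This is nondecreasing in $F$ and nonincreasing in $v$.

\begin{DEF}
The triple $(F,p,v)$ is \emph{slow} if $\pi(T;F,p,v)\le e^{-(\log T)^2}$ for all large $T$. It is \emph{fast} if the same bound holds for $\P(w_0^{F,p}(0,T)<vT)$.
\end{DEF}

Replacing $g$ by $-g(y,-z,s)$, and $w,F,p,v$ by their negatives, preserves the assumptions and exchanges the two notions. We therefore argue only for upper bounds. The theorems follow from two propositions, proved in Section \ref{sec:struct}.

\begin{prop}[Finite size criterion]\label{prop:crit}
Let $\tau$ be a large integer, and suppose that $\pi(\tau;F,p,v)\le e^{-(\log\tau)^{4/3}}$. Then, with $\eta=C(\log\tau)^{-1/20}$,
\[
\pi(T;F-\eta,p,v+\eta)\le e^{-(\log T)^2}\quad\text{whenever }\log T\geq(\log\tau)^{9/8}.
\]
\end{prop}

\begin{prop}[Dichotomy]\label{prop:dich}
For every $(F_1,p,v_1)$, either $(F,p,v)$ is slow for all $F<F_1$ and $v>v_1$, or it is fast for all $F>F_1$ and $v<v_1$.
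\end{prop}

The dichotomy says that the slow and fast regions are separated by a monotone graph, which is $\bar H$. The criterion makes the estimates uniform in $p$. This allows us to use them at the points where a test function touches $u^\ep$, without constructing correctors.

We will use three elementary facts, proved in Appendix \ref{sec:facts}. Let $w$ be either $w_\xi^F$ or $W_\xi^{F,R}$, and let $T\geq2$. Then
\begin{gather}
|w(y,s)-\ell_\xi(y)-F(s-s_\xi)|\le M(s-s_\xi),\label{eq:speed}\\
|w(y,s)-w(y',s')|\le C(1+|y-y'|+|s-s'|)\log T\quad\text{for }s,s'\in[s_\xi,s_\xi+2T],\label{eq:mod}\\
\P\big(w_\xi^F(y,s_\xi+T)>\ell_\xi(y)+vT+C\log T\big)\le\pi(T;F,v)\quad\text{for every }y\in\R^d.\label{eq:shift}
\end{gather}

\section{Local Comparison and The Construction of Barriers}

\subsection{Local comparison}
In the next lemma, $u$ and $w$ are continuous, and each is an affine function of $y$ plus a bounded function. For $s>0$ they are $C^1$ in $s$ and locally $C^{1,\alpha}$ in $y$.

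\begin{lem}[Local comparison]\label{lem:loc}
Let $\tau,R>0$, $Z\geq\max\{2,M\tau\}$, and let $\ell(y)$ be affine. Suppose that in $B_R\times(0,\tau]$
\[
u_s\le\I u+F+g(y,u,s),\qquad w_s\geq\I w+F'+g(y,w,s).
\]
Suppose that $w(\cdot,0)=\ell$, that $|w-\ell|\le Z$ on $\R^d\times[0,\tau]$, that $u(\cdot,0)\le\ell$ in $B_R$, and that $u\le\ell+Z$ in $B_{2R}\times[0,\tau]$. There is $C_0=C_0(d,\Lambda)$ such that if
\begin{equation}\label{eq:tail}
F+\T_R(u-\ell)+C_0\frac{Z\log Z}R\le F'\quad\text{in }B_R\times(0,\tau],
\end{equation}
then $u\le w+1$ in $B_{R/4}\times[0,\tau]$.
\end{lem}

\begin{proof}
Let $\theta=12Z/R$ and
\[
\psi(y,s)=\log\Big(1+\exp\big(\sqrt{1+\theta^2|y|^2}+4Ms-8Z\big)\Big).
\]
Then $\psi>0$ everywhere, $\psi<1$ in $B_{R/4}\times[0,\tau]$, and $\psi>2Z$ for $|y|\geq R$. Moreover
\[
\psi_s=4M(1-e^{-\psi})\geq2M\min\{\psi,1\}.
\]
Since $|\nabla\psi|\le\theta$ and $|D^2\psi|\le C\theta^2$, we have
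\[
\I_R\psi\le C\int_{B_R}\min\{\theta^2|h|^2,\theta|h|\}K(h)\,dh\le CZ\log Z/R .
\]

We claim that $u<w+\psi$ in $B_{2R}\times[0,\tau]$. If not, there is a first point of contact $(y,s)$, and it lies in $B_R\times(0,\tau]$. At this point $u_s\geq w_s+\psi_s$ and $\I_Ru\le\I_Rw+\I_R\psi$. Since $u\geq w\geq\ell-Z$ there,
\[
\I^Ru\le\T_R(u-\ell)+CZ/R,\qquad \I^Rw\geq-CZ/R .
\]
Finally $g(y,u,s)-g(y,w,s)\le2M\min\{\psi,1\}\le\psi_s$. Subtracting the two differential inequalities gives
\[
0\le F-F'+\T_R(u-\ell)+CZ\log Z/R .
\]
This contradicts \eqref{eq:tail} if $C_0>C$.
\end{proof}

Taking $Z=C\tau$ and using \eqref{eq:speed}, we obtain:

\begin{cor}\label{cor:loc}
There is $C_1$ such that if $\tau\geq2$, $0<\delta\le1$ and $R\geq C_1\delta^{-1}\tau\log\tau$, then $W_\xi^{F-\delta,R}\le w_\xi^F+1$ in $B_{R/4}(y_\xi)\times[s_\xi,s_\xi+\tau]$.
\end{cor}

\subsection{The barrier}
The next lemma places peaks over a sparse random set. Their slope is small, but they are concave on many scales.

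\begin{lem}[Peaks]\label{lem:peaks}
Let $T$ be large, $r=T^{1/4}$, and $0<\theta\le1$. For each $\xi\in\Xi_T$ let $E_\xi\in\G(B_r(y_\xi))$ have probability at most $q$. Outside an event of probability at most $(|\Xi_T|q)^{(\log T)/9}$, there is a smooth $\theta$-Lipschitz function $\phi:\R^d\to[0,T^{19/20}]$ such that
\begin{enumerate}
\item[(a)] $\I^R\phi\le C\theta$ in $\R^d$, for every $R>0$;
\item[(b)] $\I^R\phi\le-c\theta\log T$ in $B_r(y_\xi)$, whenever $E_\xi$ occurs and $R\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $|\Xi_T|q\le1$. Let $I=\lfloor\frac12\log T\rfloor$ and $J=\lfloor I/4\rfloor\geq\frac19\log T$. By independence, the probability that $E_\xi$ occurs for $J$ points whose projections $y_\xi$ are pairwise more than $3r$ apart is at most $(|\Xi_T|q)^J$. Discard this event. Then the union $\mathcal B$ of the balls $B_r(y_\xi)$ for which $E_\xi$ occurs is covered by $J$ balls of radius $4r$. If $\mathcal B$ is empty, take $\phi=0$.

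Otherwise let $r_i=4^{i+1}r$ for $1\le i\le I$. By mollification choose $0\le\beta_i\le1$, equal to $1$ where $\operatorname{dist}(\cdot,\mathcal B)\le r_i$ and to $0$ where $\operatorname{dist}(\cdot,\mathcal B)\geq2r_i$, with $r_i|\nabla\beta_i|+r_i^2|D^2\beta_i|\le C$. Set
\[
\phi=c_0\theta\sum_{i=1}^Ir_i\beta_i .
\]
The gradients of the $\beta_i$ have disjoint supports, so $\phi$ is $\theta$-Lipschitz for a small $c_0=c_0(d)$. Also $\phi\le C4^Ir\le CT^{\log2+1/4}\le T^{19/20}$.

For (a), let $D=\operatorname{dist}(y,\mathcal B)$. If $D\le r_i$, then $\beta_i$ has a maximum at $y$ and $\I^R\beta_i(y)\le0$. If $r_i<D\le4r_i$, which holds for at most one $i$, then $\I^R\beta_i(y)\le C/r_i$. If $D>4r_i$, then $\beta_i=0$ in $B_{D/2}(y)$ and $\I^R\beta_i(y)\le C/D$. Summing proves (a).

For (b), let $y\in\mathcal B$, so that $\I^R\beta_i(y)\le0$ for all $i$. If $B_{3r_i}(y+5r_ie_1)$ misses $\mathcal B$, then $\beta_i=0$ in $B_{r_i}(y+5r_ie_1)$, and so $r_i\I^R\beta_i(y)\le-c$. A ball of radius $4r$ that meets $B_{3r_i}(y+5r_ie_1)$ has its center at a distance between $r_i$ and $9r_i$ from $y$. Each covering ball therefore excludes at most two values of $i$, and at least $I/2$ values remain.
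\end{proof}

\subsection{Contact points}\label{sec:contact}
Fix a large $T$, a force $F$, a speed $v$, and a function $\phi$ as in Lemma \ref{lem:peaks}. Let
\[
u=w_0^F,\qquad\Phi(y,s)=p\cdot y+vs+T^{19/20}+\phi(y)+T^{-2}|y|,\qquad\Gamma=\Phi-u .
\]
Suppose that
\begin{equation}\label{eq:cross}
u(0,T)>(v+2T^{-1/20})T .
\end{equation}
Then $\Gamma(0,T)<0$. By \eqref{eq:speed} there is a first contact point $(y_*,s_*)$, with $|y_*|\le CT^3$ and $cT^{19/20}\le s_*\le T$. Thus $\Gamma\geq0$ for $s\le s_*$ and $\Gamma(y_*,s_*)=0$. Let $\xi\in\Xi_T$ be the coordinatewise integer part of $(y_*,u(y_*,s_*),s_*)$.

We will restart the evolution a time $\tau$ before the contact, from a plane lifted by $\lambda$ above the barrier. For any lattice point $\xi$, any $e\in\Z^d$, $\tau\in\mathbb N$ and $\lambda>0$, define
\[
\xi[e,\tau,\lambda]=\big(y_\xi+e,\ z_\xi+\lceil p\cdot e-v\tau+\lambda\rceil,\ s_\xi-\tau\big).
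\]
This definition involves the speed $v$ of the barrier, but not $\phi$.

\begin{lem}[Restarting]\label{lem:restart}
There is $C_2$ with the following property. Let $\zeta=\xi[e,\tau,\lambda]$, where $|e|\le T^{1/4}$, $2\le\tau\le R\le T^{1/4}$, and $\theta(|e|+2R)+C_2\le\lambda\le\tau$. Suppose that for all $(y,s)\in B_R(y_\zeta)\times[s_\zeta,s_*]$,
\begin{equation}\label{eq:force}
F+\I^R\phi(y)-\int_{R<|h|<T}\Gamma(y+h,s)K(h)\,dh+C_2\frac{\tau\log\tau}R\le F'.
\end{equation}
Then $u\le w+1$ in $B_{R/4}(y_\zeta)\times[s_\zeta,s_*]$, both for $w=w_\zeta^{F'}$ and for $w=W_\zeta^{F',R}$.
\end{lem}

\begin{proof}
Since $\Phi=u$ at the contact point and $\phi$ is $\theta$-Lipschitz, in $B_{2R}(y_\zeta)\times[s_\zeta,s_*]$ we have
\[
u\le\Phi\le z_\xi+p\cdot(y-y_\xi)+v(s-s_\xi)+\theta(|e|+2R)+C\le\ell_\zeta(y)+v(s-s_\zeta).
\]
This gives the pointwise hypotheses of Lemma \ref{lem:loc} with $Z=C\tau$. For $y\in B_R(y_\zeta)$ and $|h|\le T^2$ it also gives
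\[
(u-\ell_\zeta)(y+h,s)\le C\tau+\phi(y+h)-\phi(y)-\Gamma(y+h,s).
\]
For $|h|>T^2$ we use $|u-\ell_\zeta|+\phi\le CT$. Hence
\[
\T_R(u-\ell_\zeta)(y,s)\le\I^R\phi(y)-\int_{R<|h|<T}\Gamma(y+h,s)K(h)\,dh+\frac{C\tau}R+\frac CT .
\]
So \eqref{eq:force} implies \eqref{eq:tail} when $C_2$ is large.
\end{proof}

Contacts will be excluded as follows. Suppose that the lemma applies with $e=0$, $\lambda=\eta\tau$ and $\tau$ large, and that one of the two functions $w$ satisfies
\begin{equation}\label{eq:lag}
w(y_\zeta,s_\xi)\le z_\zeta+(v-2\eta)\tau+1 .
\end{equation}
Then \eqref{eq:mod} gives $z_\xi\le u(y_*,s_*)\le z_\xi-\eta\tau+C\log\tau$. This is a contradiction as soon as $\eta\tau>C\log\tau$.

\section{Structural Features of The Slow Region}\label{sec:struct}

\subsection{The finite size criterion}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Let $L=\log\tau$ and $\eta=L^{-1/20}$. We first prove that
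\begin{equation}\label{eq:step}
\pi(T;F-C\eta,v+3\eta)\le e^{-(\log T)^2}\quad\text{if }L^{9/8}\le\log T\le L^{13/10}.
\end{equation}
Take the barrier speed $v+2\eta$, and
\[
R=\tau L/\eta,\qquad\theta=\eta^2/(4L),\qquad\lambda=\eta\tau .
\]
Then $2\theta R=\lambda/2$ and $R+1\le T^{1/4}$. For $\xi\in\Xi_T$ and $\zeta=\xi[0,\tau,\lambda]$, let
\[
E_\xi=\big\{W_\zeta^{F-C_1\eta,R}(y_\zeta,s_\xi)>z_\zeta+v\tau+1\big\}.
\]
By Corollary \ref{cor:loc} and stationarity, $\P(E_\xi)\le e^{-L^{4/3}}$. Since $\log T\le L^{13/10}$, Lemma \ref{lem:peaks} provides $\phi$ outside an event of probability at most
\[
\exp\big(-\tfrac1{18}L^{4/3}\log T\big)\le e^{-(\log T)^2}.
\]

Let $u=w_0^{F-C\eta}$, with $C$ large. Suppose that $\phi$ exists and that there is a contact point as in Section \ref{sec:contact}, with lattice point $\xi$.

If $E_\xi$ does not occur, then by Lemma \ref{lem:peaks}(a) the condition \eqref{eq:force} holds with $F'=F-C_1\eta$. By the definition of $E_\xi$, the function $W_\zeta^{F',R}$ satisfies \eqref{eq:lag} for the barrier speed $v+2\eta$.

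If $E_\xi$ occurs, then $\I^R\phi\le-c\theta\log T\le-cL^{1/40}$ in $B_R(y_\xi)$. So \eqref{eq:force} holds with $F'=v-M$, and $w_\zeta^{F'}$ satisfies \eqref{eq:lag} by \eqref{eq:speed}.

Both cases are contradictory. Hence $u(0,T)\le(v+2\eta+2T^{-1/20})T$ whenever $\phi$ exists, and \eqref{eq:step} follows.

Now set $\tau_0=\tau$, $L_j=\log\tau_j$ and $\tau_{j+1}=\lceil\exp(L_j^{9/8})\rceil$. The conclusion of \eqref{eq:step} at $T=\tau_{j+1}$ implies the hypothesis at that scale, with the modified force and speed. So we can iterate. The intervals $[L_j^{9/8},L_j^{13/10}]$ overlap because $(9/8)^2<13/10$. The total change in force and speed is at most $C\sum_jL_j^{-1/20}\le CL^{-1/20}$. In particular all parameters stay in a bounded set.
\end{proof}

\begin{cor}[Uniformity in the slope]\label{cor:unif}
If $(F,p,v)$ is slow and $\eta>0$, there are $\sigma>0$ and $T_1$ such that
\[
\pi(T;F-\eta,p',v+\eta)\le e^{-(\log T)^2}\quad\text{for all }|p'-p|\le\sigma\text{ and }T\geq T_1 .
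\]
\end{cor}

\begin{proof}
Take a large integer $\tau$, $R=\tau^2$ and $\sigma=1/R$. Apply Lemma \ref{lem:loc} to $u=w_0^{F-\eta/2,p'}$ and $w=w_{(0,1,0)}^{F,p}$, with $Z=C\tau$. The linear part of $u-\ell$ cancels in the symmetric integral, so $\T_R(u-\ell)\le C\tau/R$ in $B_R$. We get
\[
\pi(\tau;F-\eta/2,p',v+2/\tau)\le\pi(\tau;F,p,v)\le e^{-(\log\tau)^2}.
\]
Proposition \ref{prop:crit} concludes the proof.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
Let $\tau_k=4^k$. For each $k$, at least one of the events $\{w_0^{F_1}(0,\tau_k)>v_1\tau_k\}$ and $\{w_0^{F_1}(0,\tau_k)<v_1\tau_k\}$ has probability at most $\frac12$. By symmetry we may assume that, for infinitely many $N$, the set
\[
\mathcal K=\{k:N<k\le2N,\ \pi(\tau_k;F_1,v_1)\le\tfrac12\}
\]
has at least $N/2$ elements. Fix $0<\delta<1$. We will find $\gamma>0$ with the following property.

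\smallskip
\noindent\emph{Claim. Let $v_1-M\le F_0\le F_1-4\delta$ and $v_1+\delta\le v_0<v\le v_1+2\delta$. If $(F_0,p,v_0)$ is slow, then $(F_0+\gamma,p,v')$ is slow for all $v'>v$.}
\smallskip

The triple $(v_1-M,p,v_1+\delta)$ is slow by \eqref{eq:speed}. Each use of the Claim gains $\gamma$ in force at an arbitrarily small cost in speed. After finitely many uses we find that $(F_1-4\delta,p,v_1+2\delta)$ is slow. Since $\delta$ is arbitrary, this proves the proposition.

We now prove the Claim, using a barrier of speed $v$. Let $Q=\lceil C/\delta\rceil$ with $C$ large, and let $m=m(d)$ be an integer to be fixed in Step 1. Let $N$ be as above and large, depending on all of these quantities, including $F_0,v_0,v$. Set
\[
T=4^{12N},\qquad R_k=Qk\tau_k,\qquad\theta=\frac{\delta}{1000\,mQN},\qquad e_{kj}=10(m+j)R_ke_1
\]
for $k\in\mathcal K$ and $1\le j\le m$. Since $R_{k+1}\geq4R_k$, the balls $B_{R_k+1}(e_{kj})$ are at mutual distances greater than $1$. They lie in the ball of radius $T^{1/4}=4^{3N}$. Also
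\begin{equation}\label{eq:tilt}
|e_{kj}|+2R_k\le22mR_k,\qquad22mR_k\theta\le\delta\tau_k/20 .
\end{equation}

\emph{Step 1: lagging regions.} For $\xi\in\Xi_T$ let $\zeta_{kj}=\xi[e_{kj},\tau_k,\delta\tau_k/4]$ and $W_{kj}=W_{\zeta_{kj}}^{F_1-\delta,R_k}$. Define
\[
D_{kj}=\big\{y\in B_{R_k/4}(y_\xi+e_{kj}):W_{kj}(y,s_\xi)\le\ell_{\zeta_{kj}}(y)+v_1\tau_k+Ck\big\}.
\]
By Corollary \ref{cor:loc} and \eqref{eq:shift}, for a suitable $C$ each point of the ball belongs to $D_{kj}$ with probability at least $\frac12$. So the expected measure of $D_{kj}$ is at least half that of the ball, and
\[
\P\big(|D_{kj}|\geq\tfrac14|B_{R_k/4}|\big)\geq\tfrac13 .
\]
For fixed $\xi$ these events are independent. Call $k\in\mathcal K$ \emph{good} if the event occurs for some $j$. Let $E_\xi$ be the event that fewer than $N/4$ scales are good. On $E_\xi$ at least $N/4$ scales of $\mathcal K$ are not good, so
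\[
\P(E_\xi)\le2^N(2/3)^{mN/4}.
\]
Fix $m$ so that $|\Xi_T|\P(E_\xi)\le e^{-N}$. Lemma \ref{lem:peaks} then provides $\phi$ outside an event of probability at most $e^{-N^2}$.

\emph{Step 2: a much shorter scale.} Let
\[
\tau=\lceil\exp(N^{3/4})\rceil,\qquad R=\tau N^{7/8},\qquad\eta=(v-v_0)/2 .
\]
As $N\to\infty$, both $\theta R/\tau$ and $\tau\log\tau/R$ tend to $0$. Since $(F_0,p,v_0)$ is slow, outside an event of probability at most $|\Xi_T|e^{-N^{3/2}}$ we have
\begin{equation}\label{eq:base}
w_\zeta^{F_0}(y_\zeta,s_\xi)\le z_\zeta+v_0\tau\quad\text{for all }\xi\in\Xi_T,\text{ where }\zeta=\xi[0,\tau,\eta\tau].
\end{equation}
The two exceptional events have total probability at most $e^{-(\log T)^{4/3}}$. We work outside them.

\emph{Step 3: the gain.} Let $F=F_0+2\gamma$, where $\gamma\le\delta/2$ will be fixed below. Let $u=w_0^F$, and suppose that \eqref{eq:cross} holds. Let $\xi$ be the lattice point of the contact. We show that
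\begin{equation}\label{eq:gain}
\I^R\phi(y)-\int_{R<|h|<T}\Gamma(y+h,s)K(h)\,dh\le C\theta-\frac{c\,\delta}{m^{d+1}Q}
\end{equation}
in $B_R(y_\xi)\times[s_\xi-\tau,s_*]$.

If $E_\xi$ occurs, this follows from Lemma \ref{lem:peaks}(b), since $\theta\log T\geq c\delta/(mQ)$ and $\Gamma\geq0$.

Suppose that $E_\xi$ does not occur. We have $F\le F_1-3\delta$, $\I^{R_k}\phi\le C\theta$ and $\tau_k\log\tau_k/R_k\le2/Q$. Together with \eqref{eq:tilt}, this shows that Lemma \ref{lem:restart} applies to each $\zeta_{kj}$, with radius $R_k$ and $F'=F_1-\delta$. Hence $u\le W_{kj}+1$ on $D_{kj}\times[s_\xi-\tau,s_*]$. On this set, \eqref{eq:mod} and $v\geq v_1+\delta$ give
\[
u(y,s)\le z_\xi+p\cdot(y-y_\xi)-\tfrac34\delta\tau_k+C\tau k,
\]
while \eqref{eq:tilt} gives
\[
\Phi(y,s)\geq z_\xi+p\cdot(y-y_\xi)-\tfrac1{20}\delta\tau_k-C\tau .
\]
Since $\tau k/\tau_k\to0$ uniformly in $k>N$, we get $\Gamma\geq\delta\tau_k/2$ there.

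The sets $D_{kj}$ are disjoint. Their points are at distances between $R$ and $22mR_k$ from any point of $B_R(y_\xi)$. The integral in \eqref{eq:gain} is therefore at least
\[
c\sum_{k\text{ good}}\frac{\delta\tau_kR_k^d}{(mR_k)^{d+1}}=\frac{c\,\delta}{m^{d+1}Q}\sum_{k\text{ good}}\frac1k\geq\frac{c\,\delta}{8m^{d+1}Q}.
\]
With Lemma \ref{lem:peaks}(a), this proves \eqref{eq:gain}.

\emph{Step 4: conclusion.} Fix $\gamma\le\delta/2$ so that the right side of \eqref{eq:gain} is at most $C\theta-3\gamma$. This choice does not depend on $N$, $F_0$, $v_0$ or $v$. For large $N$, Lemma \ref{lem:restart} now applies to $\zeta=\xi[0,\tau,\eta\tau]$, with radius $R$ and $F'=F_0$. But \eqref{eq:base} implies \eqref{eq:lag}, and we have a contradiction. Thus
\[
\pi(T;F_0+2\gamma,v+2T^{-1/20})\le e^{-(\log T)^{4/3}}
\]
for arbitrarily large integers $T$. Proposition \ref{prop:crit} gives the Claim.
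\end{proof}

\section{The Proofs of Theorems \ref{thm:main}, \ref{thm:bdry} and \ref{thm:vel}}

\subsection{The velocity law}
Define
\[
H^+(F,p)=\inf\{v:(F,p,v)\text{ is slow}\},\qquad H^-(F,p)=\sup\{v:(F,p,v)\text{ is fast}\}.
\]
Both are nondecreasing in $F$, and $F-M\le H^-\le H^+\le F+M$. If $F<F'$, then
\[
H^+(F,p)\le H^-(F',p).
\]
Otherwise Proposition \ref{prop:dich} would fail for any $F_1\in(F,F')$ and any $v_1$ strictly between these two numbers. So $H^+$ and $H^-$ have the same one-sided limits in $F$. We set
\[
H_*(F,p)=\lim_{F'\uparrow F}H^\pm(F',p),\qquad H^*(F,p)=\lim_{F'\downarrow F}H^\pm(F',p).
\]
Then \eqref{eq:mono} holds.

If $v>H^*(F,p)$, then $(F+2\eta,p,v-\eta)$ is slow for some $\eta>0$. By Corollary \ref{cor:unif}, $(F+\eta,p',v)$ is slow for all $p'$ near $p$. Hence $H^*\le v$ near $(F,p)$, and $H^*$ is upper semicontinuous. By symmetry $H_*$ is lower semicontinuous. Thus $\bar H=[H_*,H^*]$ is a velocity law.

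\begin{proof}[Proof of Theorem \ref{thm:vel}]
The estimate follows from $H_*\le H^-\le H^+\le H^*$. A monotone function has countably many jumps. At all other forces, the Borel--Cantelli lemma gives convergence along integer times, and \eqref{eq:mod} extends it to all times.
\end{proof}

\subsection{Limits of $u^\ep$}
Consider all rational $F$ and $v$, and all rational open balls $\mathcal P\subset\R^d$, for which there is $T_1$ with
\begin{equation}\label{eq:adm}
\pi(T;F,p',v)\le e^{-(\log T)^2}\quad\text{for all }p'\in\mathcal P\text{ and }T\geq T_1 .
\end{equation}
By the Borel--Cantelli lemma, almost surely, for each such $(F,v,\mathcal P)$ and all large integers $\tau$,
\begin{equation}\label{eq:as}
w_\zeta^{F,p'}(y_\zeta,s_\zeta+\tau)\le z_\zeta+v\tau\quad\text{for all }|\zeta|\le\tau^5\text{ and }p'\in\mathcal P\cap\tau^{-2}\Z^d .
\end{equation}
Let $\Omega_0$ be the event on which this and the symmetric lower bounds hold. It does not depend on $u_0$ or $b$.

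\begin{prop}\label{prop:limit}
On $\Omega_0$, every locally uniform limit $u$ of $u^\ep$ along a sequence $\ep\to0$ solves \eqref{eq:eff}.
\end{prop}

\begin{proof}
By Appendix \ref{sec:facts}, the $u^\ep$ are uniformly bounded and uniformly H\"older continuous on $\R^d\times[0,T]$ for each $T$. So the same is true of $u$, and $u(\cdot,0)=u_0$. We prove that $u$ is a subsolution; the other half is symmetric.

Let $u-\varphi$ attain its maximum over $\overline B_r(x_0)\times[t_0-r,t_0]$ at $(x_0,t_0)$. Since $H^*$ is upper semicontinuous, we may assume that the maximum is strict. At $(x_0,t_0)$ put
\[
a=\I_r\varphi+\I^ru+\rho*u+b,\qquad p=\nabla\varphi,
\]
and suppose that $\varphi_t>H^*(a,p)$. By Corollary \ref{cor:unif} there is a triple satisfying \eqref{eq:adm} with $F>a$, $p\in\mathcal P$ and $v<\varphi_t(x_0,t_0)$. Choose $\eta>0$ with $v+2\eta<\varphi_t(x_0,t_0)$.

Let $(x_\ep,t_\ep)\to(x_0,t_0)$ be maximum points of $u^\ep-\varphi$ in the same cylinder. Set
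\[
\tilde u(y,s)=\ep^{-1}u^\ep(\ep y,\ep s),\qquad(y_*,s_*)=(x_\ep,t_\ep)/\ep .
\]
Rescale $\varphi$ in the same way, and add a constant so that the result $\tilde\varphi$ touches $\tilde u$ from above at $(y_*,s_*)$. Let $\xi$ be the integer part of $(y_*,\tilde u(y_*,s_*),s_*)$. Let
\[
\tau=\lfloor\ep^{-1/4}\rfloor,\qquad R=\tau^{3/2},\qquad\zeta=\big(y_\xi,\ z_\xi+\lceil-(v+\eta)\tau\rceil,\ s_\xi-\tau\big).
\]
Choose $p'\in\tau^{-2}\Z^d$ within $C\tau^{-2}$ of $\nabla\varphi(x_\ep,t_\ep)$, and give $\ell_\zeta$ the slope $p'$. For small $\ep$ we have $p'\in\mathcal P$ and $|\zeta|\le\tau^5$.

Since $\ep R^2\to0$ and $R\tau^{-2}\to0$, Taylor's formula shows that in $B_{2R}(y_\xi)\times[s_\zeta,s_*]$,
\[
\tilde u\le\tilde\varphi\le z_\xi+p'\cdot(y-y_\xi)+(v+2\eta)(s-s_\xi)+C\le\ell_\zeta(y)+(v+2\eta)(s-s_\zeta).
\]
To estimate the tail, use $\tilde u\le\tilde\varphi$ for $R<|h|<r/(2\ep)$, and dominated convergence for $|h|>r/(2\ep)$. Uniformly in $B_R(y_\xi)\times[s_\zeta,s_*]$, this gives
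\begin{align*}
\T_R(\tilde u-\ell_\zeta)&\le(\I_{r/2}\varphi+\I^{r/2}u)(x_0,t_0)+C\tau/R+o(1)\\
&\le(\I_r\varphi+\I^ru)(x_0,t_0)+o(1).
\end{align*}
In the same cylinder,
\[
\tilde u_s=\I\tilde u+(\rho*u+b)(x_0,t_0)+o(1)+g(y,\tilde u,s).
\]
Since $a<F$ and $\tau\log\tau/R\to0$, Lemma \ref{lem:loc} yields $\tilde u(y_*,s_*)\le w_\zeta^{F,p'}(y_*,s_*)+1$. By \eqref{eq:as} and \eqref{eq:mod},
\[
z_\xi\le\tilde u(y_*,s_*)\le z_\xi-\eta\tau+C\log\tau,
\]
which is false for small $\ep$.
\end{proof}

\subsection{Uniqueness of the limit}
The mass $\kappa$ makes the inequality between the forces at a touching point strict. This is why jumps of $\bar H$ do no harm.

\begin{lem}[Comparison]\label{lem:comp}
Let $\delta\geq0$ and $\kappa+\delta>0$. Let $u$ be a subsolution with load $b$, and let $\hat u$ be a supersolution with load $b+\delta$. If $u\le\hat u$ at $t=0$, then $u\le\hat u$.
\end{lem}

\begin{proof}
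Otherwise $\mu=\sup_{\R^d\times[0,T]}(u-\hat u-\eta t)>0$ for some $T,\eta>0$. For $\alpha>0$ consider, on $(\R^d\times[0,T])^2$,
\[
u(x,t)-\hat u(x',t')-\eta t-\frac{|x-x'|^2+(t-t')^2}{2\alpha}.
\]
Translate in space along a maximizing sequence, and replace $u,\hat u,b$ by locally uniform limits of their translates. The limits have the same bounds and moduli of continuity. By the semicontinuity of $H^*$ and $H_*$ they are still a subsolution and a supersolution. So we may assume that the supremum, which is at least $\mu$, is attained. At the maximum, $|x-x'|+|t-t'|\le C\sqrt\alpha$. By uniform continuity, $t,t'>0$ if $\alpha$ is small.

Let $p=(x-x')/\alpha$ and $\beta=(t-t')/\alpha$. For small $r$, testing with the quadratic penalization gives
\[
\eta+\beta\le H^*(a,p),\qquad\beta\geq H_*(\hat a,p),
\]
where $a$ and $\hat a$ are the force arguments for $u$ at $(x,t)$ and for $\hat u$ at $(x',t')$. The function $E=u(\cdot,t)-\hat u(\cdot+x'-x,t')$ has a global maximum at $x$, and $E(x)\geq\mu$. Since $K+\rho\geq0$ and $\rho$ is bounded,
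\begin{align*}
a-\hat a&\le\frac{Cr}\alpha+Cr^d+\int_{|h|>r}\big(E(x+h)-E(x)\big)(K+\rho)(h)\,dh-\kappa E(x)+C\sqrt\alpha-\delta\\
&\le\frac{Cr}\alpha+Cr^d+C\sqrt\alpha-\kappa\mu-\delta .
\end{align*}
Taking first $\alpha$ and then $r$ small, we get $a<\hat a$. Then \eqref{eq:mono} gives $\eta\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bdry} and \ref{thm:main}]
Part (i) of Theorem \ref{thm:bdry} follows from the uniform H\"older bound and Proposition \ref{prop:limit}. In particular \eqref{eq:eff} always has a solution. Part (ii) then follows from Lemma \ref{lem:comp} with $\delta=0$.

For (iii), fix a rational point $(x,t)$. Let $V_c$ be the smallest closed interval containing the values at $(x,t)$ of all solutions with load $b+c$. By Lemma \ref{lem:comp}, $\sup V_c\le\inf V_{c'}$ when $c<c'$. So $V_c$ is a single point for all but countably many $c$. Outside the union of these countable sets the solution is unique.

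Finally, the strip satisfies Assumption \ref{as:J} with $\kappa=1$, and $U^\ep$ is the Poisson integral of $u^\ep$. So Theorem \ref{thm:main} follows from (ii).
\end{proof}

\section{Two Natural Questions}

Is $\bar H$ always single valued, as it is in the periodic setting of \cite{MP}? Our localization costs a small amount of force, so it cannot exclude a jump. A positive answer would remove the exceptional sets from Theorems \ref{thm:bdry}(iii) and \ref{thm:vel}.

Suppose that $g$ does not depend on $s$, and that $\bar H(\cdot,p)=\{0\}$ on an open interval. Theorem \ref{thm:vel} shows that the front moves sublinearly at these forces. Does it actually stop? This question is tied to the limits of the extremal solutions of the stationary Neumann problem, where \cite{FH} shows that the pinning interval can be discontinuous in $p$.

\appendix

\section{Useful Facts}

\subsection{Solutions of the oscillatory equations}\label{sec:facts}
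Let $P_t$ be the heat kernel of $\I$. Since $K\geq\Lambda^{-1}|h|^{-d-1}$, it is the convolution of a Poisson kernel at height $ct$ with a probability measure. Hence $\|D^jP_t\|_{L^1}\le C_jt^{-j}$, and $\|\partial_tP_t\|_{L^1}=\|\I P_t\|_{L^1}\le C/t$. For bounded $G$, the function $V(\cdot,t)=\int_0^tP_{t-s}*G(\cdot,s)\,ds$ therefore satisfies, for $t,t'\le T$,
\begin{equation}\label{eq:duh}
|V(x,t)-V(x',t')|\le C\|G\|_\infty\,\varrho\,\big(1+\log_+(T/\varrho)\big),\qquad\varrho=|x-x'|+|t-t'| .
\end{equation}

The functions $u^\ep$, $w_\xi^F-\ell_\xi$ and $W_\xi^{F,R}-\ell_\xi$ are constructed by Picard iteration in Duhamel's formula, in the class of functions that are bounded on bounded time intervals. This also gives their measurability. By \eqref{eq:duh} the right hand sides are H\"older continuous. The same kernel bounds then make the solutions $C^{1,\alpha}$ in space and $C^1$ in time, so the equations hold pointwise.

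Duhamel's formula gives \eqref{eq:speed}, and \eqref{eq:duh} gives \eqref{eq:mod}. Gronwall's inequality and \eqref{eq:duh} give bounds on $u^\ep$ and its H\"older norm that do not depend on $\ep$. The difference of two solutions of the equation in \eqref{eq:cell} solves a linear equation with a bounded potential. So the functions $w_\xi^F$ are monotone in $F$ and in the initial plane.

To prove \eqref{eq:shift}, we may take $\xi=0$. Let $y'=\lfloor y\rfloor$ and $\xi'=(y',\lceil p\cdot y'\rceil,0)$. Then $\ell_0\le\ell_{\xi'}\le\ell_0+1$, so
\[
w_0^F(y,T)\le w_{\xi'}^F(y,T)\le w_{\xi'}^F(y',T)+C\log T .
\]
The variable $w_{\xi'}^F(y',T)-z_{\xi'}$ has the law of $w_0^F(0,T)$.

\subsection{The Dirichlet-to-Neumann map of the strip}\label{sec:DtN}
Let $P$ be the Poisson kernel of the half space, so that $\partial_nP(h,0)=K(h)=c_d|h|^{-d-1}$ for $h\neq0$. Let $V$ be the bounded harmonic function in $\Sigma^1$ that vanishes on $\Sigma_0$ and equals $P$ on $\Sigma_1$. Then $0\le V\le P$, and $P-V$ is the Poisson kernel of the strip. Hence $\J u=\I u+\rho*u$ with $\rho=-\partial_nV(\cdot,0)$.

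The function $\rho$ is radial. It is bounded by the boundary gradient estimate, and $-K\le\rho\le0$. So $\rho\in L^1\cap L^\infty$ and $K+\rho\geq0$. The extension of the constant $1$ is $1-x_{d+1}$, which gives $\kappa=1$.

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions, J. Eur. Math. Soc. 20 (2018).
\bibitem{BDLS} G. Barles, F. Da Lio, P.-L. Lions and P. E. Souganidis, Ergodic problems and periodic homogenization for fully nonlinear equations in half-space type domains with Neumann boundary conditions, Indiana Univ. Math. J. 57 (2008).
\bibitem{BI} G. Barles and C. Imbert, Second-order elliptic integro-differential equations: viscosity solutions' theory revisited, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).
\bibitem{BHT} O. Blondel, M. Hil\'ario and A. Teixeira, Random walks on dynamical random environments with nonuniform mixing, Ann. Probab. 48 (2020).
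\bibitem{BT} T. Bodineau and A. Teixeira, Interface motion in random media, Comm. Math. Phys. 334 (2015).
\bibitem{CK} S. Choi and I. Kim, Homogenization for nonlinear PDEs in general domains with oscillatory Neumann boundary data, J. Math. Pures Appl. 102 (2014).
\bibitem{DDS} N. Dirr, P. Dondl and M. Scheutzow, Pinning of interfaces in random media, Interfaces Free Bound. 13 (2011).
\bibitem{DJ} P. Dondl and M. Jesenko, Threshold phenomenon for homogenized fronts in random elastic media, arXiv:1903.04952.
\bibitem{DST} P. Dondl, M. Scheutzow and S. Throm, Pinning of interfaces in a random elastic medium and logarithmic lattice embeddings in percolation, arXiv:1201.4836.
\bibitem{FH} W. M. Feldman and Z. Huang, Homogenization of a vertical oscillating Neumann condition, arXiv:2505.17298.
\bibitem{FKS} W. M. Feldman, I. Kim and P. E. Souganidis, Quantitative homogenization of elliptic PDE with random oscillatory boundary data, arXiv:1408.0254.
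\bibitem{FI1} J. Fischer and J. Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.
\bibitem{FI2} J. Fischer and J. Ingmanns, A sufficient criterion for ballistic behavior of forced geometric motions in random environments, arXiv:2611.32724.
\bibitem{GR} H. Gao and J. R. Rice, A first-order perturbation analysis of crack trapping by arrays of obstacles, J. Appl. Mech. 56 (1989).
\bibitem{GS1} N. Guillen and R. W. Schwab, Neumann homogenization via integro-differential operators, Discrete Contin. Dyn. Syst. 36 (2016).
\bibitem{GS2} N. Guillen and R. W. Schwab, Neumann homogenization via integro-differential operators, Part 2: singular gradient dependence, arXiv:1512.06027.
\bibitem{IM} C. Imbert and R. Monneau, Homogenization of first-order equations with $(u/\ep)$-periodic Hamiltonians. Part I: local equations, Arch. Ration. Mech. Anal. 187 (2008).
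\bibitem{JdG} J. F. Joanny and P. G. de Gennes, A model for contact angle hysteresis, J. Chem. Phys. 81 (1984).
\bibitem{MP} R. Monneau and S. Patrizi, Homogenization of the Peierls--Nabarro model for dislocation dynamics, J. Differential Equations 253 (2012).
\bibitem{ZZ} Y. P. Zhang and A. Zlato\v s, Optimal estimates on the propagation of reactions with fractional diffusion, Arch. Ration. Mech. Anal. 247 (2023).
\end{thebibliography}

\end{document}
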